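\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\supp}{\operatorname{supp}}

\title[Beurling's theorem for spherical sums]{Beurling's theorem for spherical Fourier sums and eigenfunction expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fourier series of a function in $H^s(\mathbb T)$ converges outside a set of capacity zero. We prove the same for spherical partial sums in every dimension $n\geq2$ and for all $0<s\leq n/2$. On $\R^n$ this was known for $s>(n-1)/2$. Our theorem applies to the spectral expansion of the Laplacian on any Riemannian manifold, and every set of capacity zero is contained in a set of divergence.

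For the spaces $L^p_s(\R^n)$ with $2<p<2n/(n-1)$, we prove the corresponding result for all $s>0$ when $n=2$. When $n\geq3$ we enlarge the known range, and show that the statement for all $s$ and $p$ is equivalent to the maximal Bochner--Riesz conjecture for these $p$. The proofs restrict thin spectral windows to Frostman measures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A function with $s$ derivatives in $L^2$ has well-defined values outside a set that is much smaller than a typical Lebesgue-null set. The size of this set is measured by a capacity. It is a classical problem to decide whether the Fourier expansion of the function recovers its values with the same precision.

Let $(M,g)$ be a smooth connected Riemannian manifold without boundary, of dimension $n\geq2$. We assume neither compactness nor completeness. Let $L$ be the Friedrichs extension of $-\Delta_g$ from $C_c^\infty(M)$, and set
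\[
\Pi_I:=\mathbf 1_I(\sqrt L),\qquad S_\lambda:=\Pi_{[0,\lambda]},\qquad W_\lambda:=e^{-L/\lambda^2}.
\]
For $f\in L^2(M)$ the functions $S_\lambda f$ and $W_\lambda f$ are smooth. On $\R^n$ and $\mathbb T^n$, the $S_\lambda f$ are the spherical partial integrals and sums of $f$. On a closed manifold they are the partial sums of its eigenfunction expansion. On a bounded domain in $\R^n$ they are those of its Dirichlet expansion.

Let $H^s$ be the domain of $(1+L)^{s/2}$. Its elements are the potentials
\[
G_sh(x):=\frac1{\Gamma(s/2)}\int_0^\infty t^{s/2-1}e^{-t}\,(e^{-tL}h)(x)\,dt,\qquad h\in L^2(M).
\]
The heat kernel is positive, so $G_sh$ is defined everywhere when $h\geq0$. We put
\[
\Capa_s(E):=\inf\{\|h\|_2^2:\ h\geq0,\ G_sh\geq1\text{ on }E\}.
\]
On $\R^n$ we also use the spaces $L^p_s=G_s(L^p)$ and the Bessel capacities $C_{s,p}$, defined with $\|h\|_p^p$ in place of $\|h\|_2^2$; see \cite{AH}.

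\subsection{Literature review}
In one dimension the problem was solved by Beurling, and by Salem and Zygmund.

\begin{theorem}\cite{Be,SZ}
If $0<s\leq1/2$ and $f\in H^s(\mathbb T)$, the Fourier series of $f$ converges outside a set of $\Capa_s$-capacity zero.
\end{theorem}

For $n\geq2$, convergence almost everywhere holds for every $s>0$, and even under a logarithmic smoothness condition. See Meaney \cite{Me} for closed manifolds, Carbery and Soria \cite{CS} for $\R^n$, and Chen, Duong and Yan \cite{CDY} for general self-adjoint operators. The method behind these results is that of Rademacher and Menshov. It loses a logarithm, which is harmless for Lebesgue measure but rules out an exact statement about capacity. The closest earlier result known to us is due to Montini.

\begin{theorem}\cite{Mo}\label{thm:montini}
Let $2\leq p<\frac{2n}{n-1}$ and $\frac{n-1}2<s\leq\frac np$. Then
\begin{equation}\tag{$Q_{s,p}$}
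S_\lambda(G_sh)\to G_sh\ \text{ outside a $C_{s,p}$-null set, for every }h\in L^p(\R^n).
\end{equation}
\end{theorem}

The upper bound on $p$ ensures that the kernel of $S_\lambda$ lies in $L^{p'}$. For $0<s\leq(n-1)/2$, only a weaker statement is obtained in \cite{Mo}. Theorem \ref{thm:montini} concerns exceptional sets of dimension $n-sp<1$, and it does not cover $H^1(\R^n)$ and Newtonian capacity for any $n\geq3$. Exceptional sets for the related localization problem are studied in \cite{CSV,CT}, and \cite{CSV} links that problem to weighted Fourier extension estimates.

Our starting point is the work of Eswarathasan and Pramanik \cite{EP} on restricting eigenfunctions to arbitrary Borel sets. They replace the set by a Frostman measure, and bound the restricted spectral projector by applying Schur's test to its $TT^*$ kernel. Only the growth of the measure on balls enters. Their estimates were refined on surfaces in \cite{GMX}.

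\subsection{Main results}
We address the following question, left open by Theorem \ref{thm:montini}.
\begin{itemize}
\item \emph{Does Beurling's theorem hold for spherical sums, with the exact capacity, for every positive order of smoothness?}
\end{itemize}

\subsubsection{Convergence outside sets of capacity zero}

\begin{theorem}\label{thm:main}
Let $(M,g)$ be as above and let $0<s\leq n/2$.
\begin{enumerate}[(a)]
\item If $f=G_sh\in H^s$, then $S_\lambda f(x)\to G_sh(x)$ as $\lambda\to\infty$, for all $x$ outside a set of $\Capa_s$-capacity zero.
\item If $\Capa_s(E)=0$, there is a real $f\in H^s$ with $\limsup_{\lambda\to\infty}S_\lambda f(x)=+\infty$ for all $x\in E$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks:}
\begin{enumerate}[1.]
\item The two parts characterize the subsets of sets of divergence for $H^s$. Part (a) is the substance of the theorem, while (b) is a routine consequence of positivity.
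\item For $M=\R^n$, part (a) is $(Q_{s,2})$ in the whole range $0<s\leq n/2$.
\item The case $s=0$ on $\R^n$ or $\mathbb T^n$ is Luzin's problem in several variables. Our method gives no information about it.
\end{enumerate}

\subsubsection{Ball growth conditions imply equiconvergence}
We deduce Theorem \ref{thm:main} from a comparison of $S_\lambda$ with the heat means, whose exceptional set is smaller still.

\begin{theorem}\label{thm:ball}
Let $0<s\leq n/2$ and $\alpha=n-2s$. Let $\mu$ be a Borel measure supported in a compact set $K\subset M$, such that
\begin{equation}\label{ball}
\mu(B_g(x,r))\leq r^\alpha\qquad\text{for all }x\in M,\ r>0.
\end{equation}
Then there is a constant $C=C(M,K,s)$ with
\begin{equation}\label{equi}
\sum_{j\geq0}\int\sup_{2^j\leq\lambda\leq2^{j+1}}|S_\lambda f-W_\lambda f|^2\,d\mu\leq C\|f\|_{H^s}^2 .
\end{equation}
Consequently, for $f\in H^s$, we have $S_\lambda f-W_\lambda f\to0$ outside a set of $(n-2s)$-dimensional Hausdorff measure zero.
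\end{theorem}

\subsubsection{Exponents $p>2$ and the Bochner--Riesz problem}
Now let $M=\R^n$. Let $\sigma(q)$ be the infimum of those $a>0$ for which the operator
\[
B^a_*f:=\sup_{\lambda>0}\bigl|(1-|D|^2/\lambda^2)_+^af\bigr|
\]
is bounded on $L^q$. The maximal Bochner--Riesz conjecture predicts that $\sigma(q)=0$ for $2\leq q\leq2n/(n-1)$. Define
\begin{equation}\label{def-b}
b(\alpha):=\begin{cases}\max\bigl(0,\alpha-\frac{n-1}2\bigr)&\text{if }0\leq\alpha\leq n/2,\\ \alpha/n&\text{if }n/2<\alpha<n.\end{cases}
\end{equation}
Note that $b(\alpha)<1$ throughout.

\begin{theorem}\label{thm:Lp}
Let $2<p<2n/(n-1)$ and $0<s\leq n/p$.
\begin{enumerate}[(a)]
\item Property $(Q_{s,p})$ holds if, for some $q\in(p,\infty)$,
\begin{equation}\label{cond}
q\,\sigma(q)\,\frac{p-2}{q-p}<1-b(n-sp).
\end{equation}
\item If $s<n/p$ and $(Q_{s,p})$ holds, then $s\geq\sigma(p)$.
\end{enumerate}
\end{theorem}

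\begin{corollary}\label{cor:Lp}
Consider the pairs $(s,p)$ with $2<p<2n/(n-1)$ and $0<s\leq n/p$.
\begin{enumerate}[(a)]
\item If $n=2$, then $(Q_{s,p})$ holds for all such pairs.
\item If $n\geq3$, then $(Q_{s,p})$ holds whenever
\[
sp>\min\Bigl(n\kappa,\ \frac{n-1}2+\kappa\Bigr),\qquad\text{where }\kappa:=\frac{p-2}{\frac{2(n+1)}{n-1}-p}\in(0,1).
\]
\item $(Q_{s,p})$ holds for all such pairs if and only if $\sigma(p)=0$ for all $2<p<2n/(n-1)$.
\end{enumerate}
\end{corollary}

\noindent\textbf{Remarks:}
\begin{enumerate}[1.]
\item The lower bound for $sp$ in part (b) is less than $(n+1)/2$ and tends to $0$ as $p\to2$. Theorem \ref{thm:montini} requires $sp>p(n-1)/2\geq n-1$.
\item For $n\geq3$, $p>2$ and small $s$ we do not prove $(Q_{s,p})$ unconditionally. By part (c), doing so amounts to proving the maximal Bochner--Riesz conjecture in this range of $p$.
\end{enumerate}

\subsection{Overview of the proof}
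\begin{enumerate}[1.]
\item As in \cite{EP}, Frostman's lemma replaces a putative exceptional set by a measure $\mu$ obeying \eqref{ball}.
\item A function of frequency at most $2\Lambda$ satisfies $\|u\|_{L^2(\mu)}^2\lesssim\Lambda^{n-\alpha}\|u\|_2^2$. If its spectrum lies in a window of relative width $\delta$, this improves by a positive power of $\delta$. The kernel argument of \cite{EP} gives such a gain for $\alpha<(n+1)/2$. For denser measures we use a theorem of Du and Zhang \cite{DZ}.
\item The Rademacher--Menshov logarithm counts the generations in a binary subdivision of the spectrum. By Step 2, the contributions of these generations now form a geometric series.
\item For $p>2$ we interpolate the gain against Bochner--Riesz estimates. For the converse, a Cantor-type construction turns a failure of those estimates into a divergence set of positive capacity.
\end{enumerate}

\subsection{Layout of the paper}
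Section \ref{sec:euclid} contains the Euclidean estimates, and Section \ref{sec:window} transfers them to $M$. Theorems \ref{thm:ball} and \ref{thm:main} are proved in Section \ref{sec:proofs}. Sections \ref{sec:Lp} and \ref{sec:cantor} treat $p>2$. The appendix puts the theorem of Du and Zhang in the form we need. Implicit constants never depend on the functions, the measures or the frequency parameters.

\section{Euclidean tools}\label{sec:euclid}

Fix $0\leq\alpha<n$. We call a Borel measure $\nu$ on $\R^n$ \emph{$\alpha$-sparse} if $\nu(B(x,r))\leq r^\alpha$ for all $x$ and all $r\geq1$. Let $Q$ range over the half-open unit lattice cubes, and put $w:=\sum_Q\nu(Q)\mathbf 1_Q$. Then $w\lesssim1$, and $w\,dx$ is $\alpha$-sparse up to a constant factor. Write
\[
\mathcal E_\rho a(x):=\int_{\Sph}e^{i\rho x\cdot\omega}a(\omega)\,d\omega .
\]

\begin{proposition}\label{prop:ext}
Let $\nu$ be $\alpha$-sparse and $\varepsilon>0$. For $R\geq2$, $1/2\leq\rho\leq2$ and every ball $B$ of radius $R$,
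\[
\int_B|\mathcal E_\rho a|^2\,w\,dx\lesssim_\varepsilon R^{b(\alpha)+\varepsilon}\|a\|_{L^2(\Sph)}^2 .
\]
\end{proposition}

\begin{proof}
For $\alpha\leq n/2$ we follow \cite[Sections 2 and 3]{EP}. The kernel of $\mathcal E_\rho\mathcal E_\rho^*$ is $O\bigl((1+|x-y|)^{-(n-1)/2}\bigr)$. By Schur's test, its norm on $L^2(B,w\,dx)$ is at most a constant times
\[
\sup_{x\in B}\int_B(1+|x-y|)^{-\frac{n-1}2}w(y)\,dy\lesssim\sum_{1\leq2^j\leq4R}2^{j(\alpha-\frac{n-1}2)}\lesssim R^{b(\alpha)+\varepsilon}.
\]
The case $\alpha>n/2$ is derived from \cite{DZ} in Section \ref{sec:appendix}.
\end{proof}

\begin{proposition}\label{prop:helm}
Let $\nu$ be $\alpha$-sparse and $0<\gamma<1-b(\alpha)$. For $R\geq2$ and $v\in H^{n+2}(\R^n)$,
\[
\int|v|^2\,d\nu\lesssim R^{-\gamma}\Bigl(\|v\|_{H^{n+1}}^2+R^2\|(\Delta+1)v\|_{H^n}^2\Bigr).
\]
\end{proposition}

\begin{proof}
We first show that, for every ball $B$ of radius $R$,
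\begin{equation}\label{local}
\int_B|v|^2w\lesssim R^{-\gamma}\bigl(\|v\|_2^2+R^2\|(\Delta+1)v\|_2^2\bigr).
\end{equation}
Write $v=v_1+v_2$, where $\widehat v_1$ is the restriction of $\widehat v$ to $1/2\leq|\xi|\leq2$. Since $\|v_2\|_2\lesssim\|(\Delta+1)v\|_2$ and $w\lesssim1$, the term $v_2$ is acceptable. Polar coordinates, Minkowski's inequality and Proposition \ref{prop:ext} give
\[
\|v_1\|_{L^2(B,w)}\lesssim R^{\frac{1-\gamma}2}\int_{1/2}^2\|\widehat v(\rho\,\cdot)\|_{L^2(\Sph)}\,d\rho .
\]
Apply the Cauchy--Schwarz inequality with the weight $1+R^2(\rho^2-1)^2$, whose reciprocal has integral $O(1/R)$. This yields \eqref{local}.

Next cover $\R^n$ by boundedly overlapping balls of radius $R$, and take cutoffs $\chi_i$ equal to $1$ on these balls and adapted to their doubles. The coefficients of $[\Delta,\chi_i]$ are $O(1/R)$. Applying \eqref{local} to each $\chi_iv$ and summing, we obtain
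\[
\int|v|^2w\lesssim R^{-\gamma}\bigl(\|v\|_{H^1}^2+R^2\|(\Delta+1)v\|_2^2\bigr).
\]
Finally, Sobolev's inequality on each cube $Q$ gives $\int|v|^2d\nu\lesssim\sum_{|\beta|\leq n}\int|\partial^\beta v|^2w$. We apply the last display to each $\partial^\beta v$.
\end{proof}

\section{Restriction of thin spectral windows}\label{sec:window}

In this section and the next, $\mu$ is supported in $K$ and obeys \eqref{ball}, and $0<\gamma<1-b(\alpha)$. Fix a relatively compact, smoothly bounded neighbourhood $\Omega$ of $K$. For $\lambda\geq1$ put
\[
\|u\|_{k,\lambda}:=\sum_{j\leq k}\lambda^{-j}\|\nabla^ju\|_{L^2(\Omega)}.
\]
Interior elliptic regularity bounds the terms with $j$ even, and interpolation bounds the others. Thus, for $u$ in the domain of $L^k$,
\begin{equation}\label{elliptic}
\|u\|_{k,\lambda}\lesssim\|(1+\lambda^{-2}L)^ku\|_2 .
\end{equation}

\begin{lemma}\label{lem:bern}
If $\lambda\geq1$ and $u=S_{2\lambda}u$, then
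\[
\|u\|_{L^2(\mu)}^2\lesssim\lambda^{n-\alpha}\|u\|_2^2\qquad\text{and}\qquad\sup_K|u|^2\lesssim\lambda^n\|u\|_2^2 .
\]
\end{lemma}

\begin{proof}
Cover $K$ by boundedly overlapping balls of radius $c/\lambda$ contained in $\Omega$. Each has $\mu$-measure $O(\lambda^{-\alpha})$. Use the rescaled Sobolev inequality on each ball, and then \eqref{elliptic}.
\end{proof}

The same argument shows that evaluation at a point is continuous on the domain of $L^n$. We use this below to evaluate spectral identities pointwise.

\begin{proposition}\label{prop:window}
Let $\Lambda\geq1$ and $\Lambda^{-1/2}\leq\delta\leq1$. If $I\subset[\Lambda,2\Lambda]$ is an interval of length at most $\delta\Lambda$, then
\[
\|\Pi_If\|_{L^2(\mu)}^2\lesssim\delta^\gamma\Lambda^{n-\alpha}\|\Pi_If\|_2^2 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:bern} we may assume that $\delta\leq1/2$ and that $\Lambda$ is large. Put $u=\Pi_If$, $\lambda=\inf I$ and $R=1/\delta$, so that $R/\lambda\leq1/R$ and $R/\lambda\leq\Lambda^{-1/2}$. Cover $K$ by balls $B_g(x_i,R/\lambda)$ with $x_i\in K$, whose doubles lie in $\Omega$ and have bounded overlap.

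Use the coordinates $y\mapsto\exp_{x_i}(y/\lambda)$ for $|y|<2R$, and let $u_i$ denote $u$ in these coordinates. There we have $\lambda^{-2}\Delta_g=\Delta+A_i$. The operator $A_i$ has order two, and its coefficients and their derivatives are $O(R/\lambda)=O(1/R)$. Let $\chi$ be a cutoff adapted to $B(0,2R)$ and equal to $1$ on $B(0,R)$. Then
\[
(\Delta+1)(\chi u_i)=\chi\,(\lambda^{-2}\Delta_g+1)u_i-\chi A_iu_i+[\Delta,\chi]u_i .
\]
The last two terms have $H^n$ norm $O(R^{-1}\|u_i\|_{H^{n+2}(B(0,2R))})$.

In these coordinates, the restriction of $\lambda^\alpha\mu$ to $B_g(x_i,R/\lambda)$ is $\alpha$-sparse up to a constant. We apply Proposition \ref{prop:helm} to $\chi u_i$, undo the scaling, and sum in $i$:
\[
\int|u|^2d\mu\lesssim\lambda^{n-\alpha}R^{-\gamma}\Bigl(\|u\|_{n+2,\lambda}^2+R^2\|(1-\lambda^{-2}L)u\|_{n,\lambda}^2\Bigr).
\]
By \eqref{elliptic} and the spectral theorem, $\|u\|_{n+2,\lambda}\lesssim\|u\|_2$ and $\|(1-\lambda^{-2}L)u\|_{n,\lambda}\lesssim\delta\|u\|_2$. The claim follows.
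\end{proof}

\section{Proof of Theorems \ref{thm:ball} and \ref{thm:main}}\label{sec:proofs}

For fixed $x$, the function $\lambda\mapsto S_\lambda f(x)$ is right continuous. All the suprema below are therefore Borel functions of $x$.

\subsection{A maximal estimate without logarithmic loss}

\begin{proposition}\label{prop:block}
For $\Lambda\geq1$,
\[
\Bigl\|\sup_{\Lambda\leq\lambda\leq2\Lambda}|\Pi_{(\Lambda,\lambda]}f|\Bigr\|_{L^2(\mu)}\lesssim\Lambda^{\frac{n-\alpha}2}\|\Pi_{(\Lambda,2\Lambda]}f\|_2 .
\]
\end{proposition}

\begin{proof}
We may assume that $f=\Pi_{(\Lambda,2\Lambda]}f$. Let $\mathcal D_\ell$ be the partition of $(\Lambda,2\Lambda]$ into $2^\ell$ equal intervals that are closed on the right. Let $\ell_0$ be the largest integer with $2^{\ell_0}\leq\Lambda^{1/2}$. Each $(\Lambda,\lambda]$ is a disjoint union of at most one interval from each $\mathcal D_\ell$ with $\ell\leq\ell_0$, and an initial segment of one $J\in\mathcal D_{\ell_0}$. The supremum is thus at most
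\begin{equation}\label{split}
\sum_{\ell\leq\ell_0}\Bigl(\sum_{I\in\mathcal D_\ell}|\Pi_If|^2\Bigr)^{1/2}+\Bigl(\sum_{J\in\mathcal D_{\ell_0}}\sup_\lambda|\Pi_{J\cap[0,\lambda]}f|^2\Bigr)^{1/2}.
\end{equation}
By Proposition \ref{prop:window} and orthogonality, the first sum has $L^2(\mu)$ norm at most
\[
C\sum_{\ell\geq0}2^{-\ell\gamma/2}\Lambda^{\frac{n-\alpha}2}\|f\|_2\lesssim\Lambda^{\frac{n-\alpha}2}\|f\|_2 .
\]

Now fix $J\in\mathcal D_{\ell_0}$. Proposition \ref{prop:window}, applied to $J$ and the function $\Pi_If$, shows that
\begin{equation}\label{fine}
\|\Pi_If\|_{L^2(\mu)}\lesssim\Lambda^{\frac{n-\alpha}2-\frac\gamma4}\|\Pi_If\|_2\qquad\text{for every Borel set }I\subset J.
\end{equation}
Since the spectrum in $J$ may be of any type, we discretize it as follows. By Lemma \ref{lem:bern}, evaluation at $x\in K$ on the range of $\Pi_J$ is represented by a vector $e_x$ with $\|e_x\|_2^2\lesssim\Lambda^n$. By elliptic regularity it depends continuously on $x$. The formula
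\[
m(I):=\int\|\Pi_Ie_x\|_2^2\,d\mu(x)
\]
defines a measure on $J$ of mass $O(\Lambda^n)$. Choosing points successively from the left, we can write $J=(t_0,t_N]$ with $t_0<\dots<t_N$ and $N\lesssim\Lambda^n$, so that each open interval $I_k=(t_{k-1},t_k)$ has $m(I_k)\leq1$.

The sets $I_1,\{t_1\},I_2,\{t_2\},\dots$ partition $J$. Each $J\cap[0,\lambda]$ is the union of an initial run of these sets and a subset $I'$ of one $I_k$. We have
\[
|\Pi_{I'}f(x)|\leq\|\Pi_{I_k}f\|_2\,\|\Pi_{I_k}e_x\|_2 .
\]
The supremum of these remainders therefore has $L^2(\mu)$ norm at most
\[
\Bigl(\sum_km(I_k)\|\Pi_{I_k}f\|_2^2\Bigr)^{1/2}\leq\|\Pi_Jf\|_2 .
\]
We split the initial runs into binary blocks, as in \eqref{split}. There are $O(\log2\Lambda)$ generations. By \eqref{fine} and orthogonality, each contributes $O(\Lambda^{\frac{n-\alpha}2-\frac\gamma4}\|\Pi_Jf\|_2)$. Since $\Lambda^{-\gamma/4}\log2\Lambda\lesssim1$, we conclude that
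\[
\Bigl\|\sup_\lambda|\Pi_{J\cap[0,\lambda]}f|\Bigr\|_{L^2(\mu)}\lesssim\Lambda^{\frac{n-\alpha}2}\|\Pi_Jf\|_2 .
\]
Squaring and summing over $J$ bounds the second term in \eqref{split}.
\end{proof}

\subsection{The main theorems}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:ball}}]
Put $f_0=S_1f$ and $f_i=\Pi_{(2^{i-1},2^i]}f$ for $i\geq1$. For $\Lambda=2^j\leq\lambda\leq2\Lambda$,
\[
S_\lambda f-W_\lambda f=\Pi_{(\Lambda,\lambda]}f+(S_\Lambda-W_\Lambda)f-\int_\Lambda^\lambda\partial_\tau W_\tau f\,d\tau .
\]
Proposition \ref{prop:block} controls the first term. On the spectrum of $f_i$, the multipliers of $S_\Lambda-W_\Lambda$ and of $\Lambda\,\partial_\tau W_\tau$ are $O(4^{-|i-j|})$, uniformly for $\Lambda\leq\tau\leq2\Lambda$. We apply Lemma \ref{lem:bern} to each piece at its own frequency $2^i$, and recall that $(n-\alpha)/2=s$. This gives
\[
\Bigl\|\sup_{2^j\leq\lambda\leq2^{j+1}}|S_\lambda f-W_\lambda f|\Bigr\|_{L^2(\mu)}\lesssim\sum_{i\geq0}4^{-|i-j|}\,2^{is}\|f_i\|_2 .
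\]
Young's inequality for sequences now yields \eqref{equi}.

Let $E$ be the Borel set where $S_\lambda f-W_\lambda f$ does not tend to $0$. Suppose that $\mathcal H^\alpha(E)>0$. Frostman's lemma \cite[Theorem 8.8]{Ma}, applied in a coordinate chart, gives a nonzero measure $\mu$ with compact support in $E$ that obeys \eqref{ball}. If $\alpha=0$ we take a point mass. By \eqref{equi} we have $\mu(E)=0$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
It follows from the definition that $\Capa_s$ is countably subadditive, and that
\begin{equation}\label{weak}
\Capa_s\{G_s|h|>t\}\leq t^{-2}\|h\|_2^2 .
\end{equation}

(a) We first check that $\mathcal H^{n-2s}$-null sets have capacity zero. If $s=n/2$, such sets are empty. Otherwise let $\chi$ be a bump function equal to $1$ on a small ball of radius $r$, and let $h_r=(1+L)^{s/2}\chi$. Interpolation between integer powers of $L$ gives $\|h_r\|_2^2\lesssim r^{n-2s}$, locally uniformly in the centre. Since $G_s|h_r|\geq G_sh_r=\chi$ everywhere, the ball has capacity $O(r^{n-2s})$. The claim follows by subadditivity.

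By Theorem \ref{thm:ball}, it remains to show that $W_\lambda f\to G_sh$ outside a set of capacity zero. Put $h^*=\sup_{t>0}e^{-tL}|h|$. The maximal theorem for symmetric contraction semigroups \cite{St,Co} gives $\|h^*\|_2\lesssim\|h\|_2$. By Fubini's theorem, $|W_\lambda G_sh|\leq G_sh^*$ everywhere. If $h$ has bounded spectrum, then $W_\lambda G_sh\to G_sh$ everywhere. For general $h$, put $h_N=h-S_Nh$. Wherever $G_s|h|$ and $G_s|h_N|$ are finite,
\[
\limsup_{\lambda\to\infty}|W_\lambda f-G_sh|\leq G_s(h_N^*+|h_N|).
\]
Apply \eqref{weak} and let $N\to\infty$.

(b) Choose $h_k\geq0$ with $\|h_k\|_2\leq2^{-k}$ and $G_sh_k\geq1$ on $E$. Put $h=\sum h_k$ and $f=G_sh$, so that $G_sh=\infty$ on $E$. For $x\in E$, Fatou's lemma gives
\[
e^{-tL}f(x)=\frac1{\Gamma(s/2)}\int_t^\infty(\tau-t)^{s/2-1}e^{t-\tau}(e^{-\tau L}h)(x)\,d\tau\longrightarrow\infty\qquad(t\to0).
\]
On the other hand, $e^{-tL}f(x)=\int_0^\infty2t\lambda e^{-t\lambda^2}S_\lambda f(x)\,d\lambda$ is an average of the partial sums. These are bounded for bounded $\lambda$, so their upper limit is $+\infty$.
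\end{proof}

\section{Exponents $p>2$: Proof of Theorem \ref{thm:Lp}(a)}\label{sec:Lp}

From now on $M=\R^n$. Let $\delta$ range over the numbers $2^{-\ell}$ with $\ell\geq3$. A \emph{standard family} is a family of smooth functions $m_\delta$ supported in $[1-2\delta,1-\delta/2]$, with $|m_\delta^{(k)}|\leq C_k\delta^{-k}$ for all $k$. Put
\[
T_{\delta,\lambda}:=m_\delta(|D|/\lambda),\qquad M_\delta f:=\sup_{1\leq\lambda\leq2}|T_{\delta,\lambda}f| .
\]
For $1\leq\lambda\leq2$, the kernel of $T_{\delta,\lambda}$ obeys the familiar bound
\begin{equation}\label{kernel}
|k_{\delta,\lambda}(x)|\lesssim_N\delta\,(1+|x|)^{-\frac{n-1}2}(1+\delta|x|)^{-N}.
\end{equation}
Its $L^{p'}$ norm is thus $O(\delta^{\frac{n+1}2-\frac n{p'}})$, and this exponent is positive for $p<2n/(n-1)$.

Let $\mathcal P_\Lambda$ be a smooth Littlewood--Paley projection whose multiplier equals $1$ for $\Lambda/2\leq|\xi|\leq2\Lambda$ and is supported in $\Lambda/4\leq|\xi|\leq4\Lambda$. Then $T_{\delta,\lambda}=T_{\delta,\lambda}\mathcal P_\Lambda$ for $\Lambda\leq\lambda\leq2\Lambda$. We record two well-known facts.

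\begin{lemma}\label{lem:BR}
Let $2\leq q<\infty$ and $a>0$.
\begin{enumerate}[(a)]
\item If $B_*^a$ is bounded on $L^q$, then $\|M_\delta\|_{L^q\to L^q}\lesssim\delta^{-a}$ for every standard family.
\item If $\|M_\delta\|_{L^q\to L^q}\lesssim\delta^{-a}$ for every standard family, then $\sigma(q)\leq a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F$ be the Weyl derivative of order $a+1$ of $u\mapsto m_\delta(\sqrt u)$. It vanishes for $u>1$, and $|F(u)|\lesssim\delta^{-a-1}(1+|1-u|/\delta)^{-a-2}$. Since
\[
m_\delta(t)=c_a\int_0^1u^aF(u)\,(1-t^2/u)_+^a\,du,
\]
we have $M_\delta f\lesssim\delta^{-a}B_*^af$.

(b) For $a'>a$, write $(1-t^2)_+^{a'}$ as a smooth function plus $\sum_\delta\delta^{a'}m_\delta(t)$, for a standard family. The smooth part is controlled by the Hardy--Littlewood maximal function. By scaling,
\[
\Bigl\|\sup_{\lambda>0}|T_{\delta,\lambda}f|\Bigr\|_q^q\lesssim\delta^{-aq}\sum_{j\in\Z}\|\mathcal P_{2^j}f\|_q^q\lesssim\delta^{-aq}\|f\|_q^q .
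\]
Now sum in $\delta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:Lp}(a)}]
Put $\alpha=n-sp$, and let $\nu$ be $\alpha$-sparse. Let $0<\gamma<1-b(\alpha)$.

For $1\leq\lambda\leq2$, the functions $T_{\delta,\lambda}f$ and $\partial_\lambda T_{\delta,\lambda}f$ have spectrum within $4\delta$ of the sphere of radius $\lambda$. After a dilation, Proposition \ref{prop:helm} with $R=1/\delta$ shows that any such function $v$ satisfies $\|v\|^2_{L^2(\nu)}\lesssim\delta^\gamma\|v\|_2^2$. We combine this with the inequality
\[
(M_\delta f)^2\lesssim\delta^{-1}\int_1^2|T_{\delta,\lambda}f|^2\,d\lambda+\delta\int_1^2|\partial_\lambda T_{\delta,\lambda}f|^2\,d\lambda .
\]
Each $\xi$ lies in the support of these multipliers only for a set of $\lambda$ of measure $O(\delta)$. Plancherel's theorem therefore gives
\begin{equation}\label{L2}
\|M_\delta f\|_{L^2(\nu)}\lesssim\delta^{\gamma/2}\|f\|_2 .
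\end{equation}

Let $\phi$ be an even Schwartz function with $\widehat\phi=1$ on $B(0,2)$. Then $M_\delta f\leq|\phi|*M_\delta f$ and $|\phi|*\nu\lesssim1$. By Jensen's inequality and Lemma \ref{lem:BR}(a),
\begin{equation}\label{Lq}
\|M_\delta f\|_{L^q(\nu)}\lesssim\|M_\delta f\|_q\lesssim_\varepsilon\delta^{-\sigma(q)-\varepsilon}\|f\|_q .
\end{equation}
Write $\frac1p=\frac{1-\theta}2+\frac\theta q$, so that $\frac{2\theta}{1-\theta}=\frac{q(p-2)}{q-p}$. By \eqref{cond} we can choose $\gamma$ and $\varepsilon$ so that
\[
c:=(1-\theta)\gamma/2-\theta(\sigma(q)+\varepsilon)>0 .
\]
Linearizing the supremum and interpolating \eqref{L2} with \eqref{Lq}, we get $\|M_\delta f\|_{L^p(\nu)}\lesssim\delta^c\|f\|_p$. If $\mu$ obeys \eqref{ball}, rescaling gives
\begin{equation}\label{Lpblock}
\Bigl\|\sup_{\Lambda\leq\lambda\leq2\Lambda}|T_{\delta,\lambda}f|\Bigr\|_{L^p(\mu)}\lesssim\delta^c\Lambda^s\|\mathcal P_\Lambda f\|_p .
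\end{equation}

Now write $\mathbf 1_{[0,1)}=\varphi+\sum_\delta m_\delta$ on $[0,\infty)$, for a standard family and a smooth compactly supported $\varphi$ equal to $1$ near $0$. By \eqref{kernel} the corresponding series of kernels converges in $L^{p'}$. Hence $S_\lambda f=\varphi(|D|/\lambda)f+\sum_\delta T_{\delta,\lambda}f$ at every point. We sum \eqref{Lpblock} in $\delta$ and use the Littlewood--Paley inequality, recalling that $p\geq2$:
\[
\sum_{j\geq0}\int\sup_{2^j\leq\lambda\leq2^{j+1}}\bigl|S_\lambda f-\varphi(|D|/\lambda)f\bigr|^p\,d\mu\lesssim\sum_{j\geq0}2^{jsp}\|\mathcal P_{2^j}f\|_p^p\lesssim\|f\|_{L^p_s}^p .
\]
By Frostman's lemma, $S_\lambda f-\varphi(|D|/\lambda)f\to0$ outside an $\mathcal H^{n-sp}$-null set. Such a set is $C_{s,p}$-null, since a ball of radius $r\leq1$ has capacity $O(r^{n-sp})$.

Finally, $|\varphi(|D|/\lambda)G_sh|\lesssim G_s(h^\sharp)$, where $h^\sharp$ is the Hardy--Littlewood maximal function of $h$. The density argument of Section \ref{sec:proofs}, with Schwartz functions as the dense class, shows that $\varphi(|D|/\lambda)G_sh\to G_sh$ outside a $C_{s,p}$-null set.
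\end{proof}

\section{A Cantor-type construction: Proof of Theorem \ref{thm:Lp}(b) and Corollary \ref{cor:Lp}}\label{sec:cantor}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:Lp}(b)}]
Suppose that $s<\sigma(p)$ and $s<n/p$. By Lemma \ref{lem:BR}(b), there are a standard family, a number $\varepsilon>0$ and a sequence $\delta\to0$ along which $\|M_\delta\|_{L^p\to L^p}\geq\delta^{-s-3\varepsilon}$. We consider only small $\delta$ in this sequence. Let $\eta\in(0,sp/2)$ be a small number, fixed in Step 2, and put
\[
R=\delta^{-1-\eta},\qquad\beta=n-sp+\eta,\qquad A=1+\frac{4n}{sp},\qquad\Lambda=R^A .
\]

\emph{Step 1: A local example.} By \eqref{kernel}, we have $|k_{\delta,\lambda}(x)|\lesssim_N|x|^{-N}$ for $|x|\geq R$. Decomposing $\R^n$ into cubes of side $R$ and translating, we find $u$ supported in $[-R,2R]^n$ with
\[
\|u\|_p=1,\qquad\|M_\delta u\|_{L^p([0,R]^n)}\gtrsim\delta^{-s-3\varepsilon}.
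\]
The function $M_\delta u$ is continuous and $O(1)$. Pigeonholing among $O(\log R)$ dyadic levels gives $t$ with $R^{-n}\leq t\lesssim1$, such that the open set $Y=\{x\in(0,R)^n:M_\delta u(x)>t\}$ satisfies
\begin{equation}\label{Y}
t^p|Y|\geq\delta^{-(s+2\varepsilon)p}.
\end{equation}
In particular, $1\leq|Y|\leq R^n$.

\emph{Step 2: Periodization.} Define $P$ by $P^n=|Y|(\Lambda/R)^{n-\beta}$, and put $d=P/\Lambda$. Then $P\geq R^2$ and $d^n\leq(R/\Lambda)^\beta$, so $d\to0$. Set
\[
F(x)=t^{-1}\sum_{k\in\Z^n,\ |dk|\leq2}u(\Lambda x-Pk),\qquad f_\delta=\mathcal P_\Lambda F,\qquad U_\delta=\bigcup_{k\in\Z^n}\Lambda^{-1}(Y+Pk).
\]
The $O(d^{-n})$ summands of $F$ have disjoint supports, so $\|F\|_p^p\lesssim t^{-p}P^{-n}$. By \eqref{Y},
\[
\|f_\delta\|_{L^p_s}^p\lesssim\Lambda^{sp}t^{-p}P^{-n}\leq\delta^{(s+2\varepsilon)p}R^{sp+(A-1)\eta}\leq\delta^{\varepsilon p},
\]
once $\eta$ is small enough. At a point of $U_\delta$ in the closed unit ball, one summand of $F$ contributes more than $1$ to $\sup_{\Lambda\leq\lambda\leq2\Lambda}|T_{\delta,\lambda}F|$. The others contribute $O(R^{-1})$ in total, by the decay of the kernel and the bounds $P\geq R^2$ and $t\geq R^{-n}$. Hence
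\begin{equation}\label{large}
\sup_{\Lambda\leq\lambda\leq2\Lambda}|T_{\delta,\lambda}f_\delta|\geq\tfrac12\qquad\text{on }U_\delta\cap\overline{B(0,1)} .
\end{equation}

\emph{Step 3: A Frostman measure.} Choose $\zeta\in C_c(Y)$ with $0\leq\zeta\leq1$ and $\int\zeta\geq|Y|/2$. The function
\[
\omega_\delta(x)=\frac{P^n}{\int\zeta}\sum_{k\in\Z^n}\zeta(\Lambda x-Pk)
\]
is continuous and $d\Z^n$-periodic, has mean one, and is supported in $U_\delta$. Moreover,
\begin{equation}\label{omega}
\int_{B(x,r)}\omega_\delta\lesssim r^\beta\qquad(0<r\leq1).
\end{equation}
For $r\leq R/\Lambda$ this follows from $\omega_\delta\leq2(\Lambda/R)^{n-\beta}$. For $R/\Lambda\leq r\leq d$ the integral is $O(d^n)$, and $d^n\leq(R/\Lambda)^\beta$. For $r\geq d$ it is $O(r^n)$.

Fix $\tau\in(n-sp,\beta)$. For a nonzero continuous $a\geq0$ supported in the unit ball, put $N(a)=\sup_{x,r}r^{-\tau}\int_{B(x,r)}a$. As $\delta\to0$, periodicity gives $\int_Ba\omega_\delta-\int_Ba\to0$, uniformly over all balls $B$. Using this for balls of radius at least $r_0$, and \eqref{omega} for smaller ones, with $r_0$ small depending on $a$, we obtain
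\[
\int a\omega_\delta\to\int a,\qquad\limsup_{\delta\to0}N(a\omega_\delta)\leq N(a).
\]
Start from such a function $a_0$ with integral one. We can then choose $\delta_1,\delta_2,\dots$ in turn, with associated frequencies $\Lambda_i$, so that the functions $a_i=a_{i-1}\omega_{\delta_i}$ satisfy
\[
\tfrac12<\int a_i<2,\qquad N(a_i)<N(a_0)+1,
\]
and so that $\|f_{\delta_i}\|_{L^p_s}\leq4^{-i}$ and $\Lambda_{i+1}\geq100\Lambda_i$. A weak-$*$ limit point $\mu$ of the measures $a_i\,dx$ is nonzero and satisfies $\mu(B(x,r))\lesssim r^\tau$. It is supported in $\overline{B(0,1)}\cap\bigcap_iU_{\delta_i}$.

\emph{Step 4: Divergence.} Let $f=\sum_i2^if_{\delta_i}\in L^p_s$. The spectra of the summands are separated, so \eqref{large} gives $\sup_\lambda|T_{\delta_i,\lambda}f|\geq2^{i-1}$ on $\supp\mu$. Since
\[
T_{\delta,\lambda}f=-\int m_\delta'(v)\,S_{v\lambda}f\,dv\qquad\text{and}\qquad\int|m_\delta'|\lesssim1,
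\]
the sums $S_\lambda f(x)$ are unbounded as $\lambda\to\infty$ at every $x\in\supp\mu$.

This set has positive capacity. Indeed, $\|\mathbf 1_{B(0,r)}*\mu\|_{p'}\lesssim r^{\tau/p+n/p'}$, and the kernel of $G_s$ is $O(|x|^{s-n})$ with exponential decay. As $\tau>n-sp$, a dyadic decomposition gives $G_s\mu\in L^{p'}$. If $h\geq0$ and $G_sh\geq1$ on $\supp\mu$, then $\mu(\R^n)\leq\|G_s\mu\|_{p'}\|h\|_p$. Thus $C_{s,p}(\supp\mu)>0$, and $(Q_{s,p})$ fails.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:Lp}}]
(a) Carbery \cite{Ca} proved that $\sigma(4)=0$ when $n=2$. So \eqref{cond} holds with $q=4$.

(b) For $q=2(n+1)/(n-1)$, Christ \cite{Ch} proved that $\sigma(q)\leq n(\frac12-\frac1q)-\frac12=\frac1q$. So \eqref{cond} holds if $\kappa<1-b(n-sp)$. By \eqref{def-b}, this is the stated condition.

(c) Suppose that $\sigma$ vanishes on $(2,2n/(n-1))$. Then \eqref{cond} holds with any $q\in(p,2n/(n-1))$. For the converse, let $s\to0$ in Theorem \ref{thm:Lp}(b).
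\end{proof}

\section{Appendix: From spherical averages to weighted estimates}\label{sec:appendix}

We use the following result.

\begin{theorem}\cite[Theorem 2.8]{DZ}\label{thm:DZ}
Let $n\geq2$, $n/2<\alpha<n$ and $\beta<(n-1)\alpha/n$. Let $\mu$ be a probability measure supported in the unit ball of $\R^n$, with $\sup_{x,r}r^{-\alpha}\mu(B(x,r))<\infty$. Then
\[
\sup_{T>1}T^\beta\|\widehat\mu(T\,\cdot)\|^2_{L^2(\Sph)}<\infty .
\]
\end{theorem}

The case $n=2$ is due to Wolff \cite{Wo}. That such estimates are equivalent to weighted extension estimates is known; see \cite{Wo,BBCR}. We include the argument because we need constants that are uniform in the measure.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:ext} for $\alpha>n/2$}]
After a lattice translation and an enlargement of $R$ by a constant factor, we may take $B=B(0,R)$. The complex measures on the closed ball of radius $1/2$ form a Banach space under the norm $\|\mu\|_*=\sup_{x,r}r^{-\alpha}|\mu|(B(x,r))$. By Theorem \ref{thm:DZ} and the uniform boundedness principle,
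\[
\|\widehat\mu(T\,\cdot)\|_{L^2(\Sph)}\lesssim T^{-\beta/2}\|\mu\|_*\qquad(T>1).
\]
Let $w'=\sum_Qw'_Q\mathbf 1_Q\geq0$ be supported in $B(0,CR)$, with $w'dx$ $\alpha$-sparse. If $|\psi|\leq1$, the image of $R^{-\alpha}\psi w'dx$ under $x\mapsto x/(4CR)$ has norm $O(1)$. By duality, $\int|\mathcal E_\rho a|\,w'\lesssim R^{\alpha-\beta/2}\|a\|_2$. The derivatives of $\mathcal E_\rho a$ are of the same form, so Sobolev's inequality on each cube gives
\begin{equation}\label{L1}
\sum_Qw'_Q\sup_Q|\mathcal E_\rho a|\lesssim R^{\alpha-\beta/2}\|a\|_2 .
\end{equation}

Now let $\|a\|_2=1$ and $t>0$. Let $X$ be the union of the cubes $Q$ that meet $B$ and satisfy $\sup_Q|\mathcal E_\rho a|>t$. Put $m=\int_Xw\lesssim R^\alpha$, assume that $m>0$, and let $N=\lceil R^\alpha/m\rceil$. Choose $x_1,\dots,x_N$ independently and uniformly in $\Z^n\cap[-R,R]^n$, and set
\[
w'=\sum_{i=1}^N(w\mathbf 1_X)(\cdot-x_i).
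\]
Consider a ball of radius $r$ with $1\leq r\lesssim R$. Each translate gives it mass $O(r^\alpha)$, and the expected total mass is $O(Nm(r/R)^n)=O(r^\alpha)$. Apply Chernoff's inequality and a union bound over balls with lattice centres and dyadic radii. We find a choice of the $x_i$ for which $w'dx/(C\log R)$ is $\alpha$-sparse.

Let $a'(\omega)=\sum_i\epsilon_ie^{-i\rho x_i\cdot\omega}a(\omega)$, with independent random signs $\epsilon_i$. Then $\mathbb E\|a'\|_2^2=N$. By Jensen's inequality, $\mathbb E\sup_Q|\mathcal E_\rho a'|>t$ whenever $Q-x_i\subset X$ for some $i$. Hence \eqref{L1} gives
\[
tNm\lesssim R^{\alpha-\beta/2}N^{1/2}\log R .
\]
Since $Nm\geq R^\alpha$, it follows that $t^2m\lesssim R^{\alpha-\beta}\log^2R$.

We have $|\mathcal E_\rho a|\lesssim1$, and the values below $R^{-\alpha}$ contribute $O(1)$ to $\int_B|\mathcal E_\rho a|^2w$. Summing over the remaining $O(\log R)$ dyadic values of $t$, we obtain
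\[
\int_B|\mathcal E_\rho a|^2w\lesssim R^{\alpha-\beta}\log^3R .
\]
Finally, $\alpha-\beta$ can be taken arbitrarily close to $\alpha/n=b(\alpha)$.
\end{proof}

\end{document}
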